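# Infinite chess with finitely many pieces is Π¹₁-complete, and its omega one is ω₁^CK

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether White can force mate from a finite position of infinite chess is Π¹₁-complete. In particular it is undecidable, which answers a question of Stanley. We also prove that the game values of finite positions are exactly the computable ordinals, as conjectured by Evans and Hamkins. Both results come from a single finite position in which only the location of one queen varies.

## 1. Introduction

Infinite chess is played on ℤ². We use the standard rules of [BHS, EH, EHP]. There is no promotion, castling, double pawn step, fifty-move rule or repetition rule, and infinite play is a draw. A position is *finite* if it has finitely many pieces.

The positions won for White are those that have an ordinal *value*, defined as follows.

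- If Black is mated, the value is 0.
- If White is to move, it is α+1, where α is the least value he can move to.
- If Black is to move, has a legal move, and all her moves lead to positions with values, it is the supremum of those values.

The *omega one of chess*, ω₁^Ch, is the supremum of the values of finite positions.

### Previous results

Stanley [St] asked whether it is decidable that White can force mate from a given finite position. Brumleve, Hamkins and Schlicht [BHS] proved that mate in n is decidable, uniformly in n. They conjectured that the general problem is undecidable and not even arithmetic, and left open whether it is hyperarithmetic.

Following a question of Wästlund [Wä], Evans and Hamkins proved ω₁^Ch ≤ ω₁^CK and conjectured equality [EH, Theorem 4 and Conjecture 5].

With *infinitely* many pieces, the values ω³ [EH] and ω⁴ [EHP] were constructed. Bolan and Tsevas [BT] then settled the infinite case: such positions simulate all open games and realize all countable ordinals. Their construction lays out the whole game tree on the board, so it does not apply to finite positions. For finite positions, the largest values I know of in the literature have the form ω·n (see [EH] and the survey [Br]). Informal constructions have, to my knowledge, reached only small powers of ω.

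### New results

**Theorem 1.**

(a) The set of finite positions from which White can force mate is Π¹₁-complete. In particular it is not decidable, arithmetic or hyperarithmetic.

(b) The values of finite positions are exactly the computable ordinals. Hence ω₁^Ch = ω₁^CK.

(c) The set of finite positions that are mate in n for some n is Σ⁰₁-complete.

There is a constant N such that all three statements remain true for positions with at most N pieces.

Theorem 1 follows from a universality theorem. Let φ_e be the e-th partial computable function. The game G_e starts from the empty sequence. At a sequence s of natural numbers, one computes φ_e(s).

- If the computation diverges, the game is drawn.
- If it returns 0, White wins.
- Otherwise Black names a number b, White names a number w, and play continues from sbw.

Infinite play is a draw. The value |s| is 0 in the second case. In the third it is sup_b min_w (|sbw|+1), when this is defined. Up to dummy moves, every computable open game is some G_e.

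**Theorem 2.** There are a finite arrangement A of pieces and a square (x₀,y₀) with the following property. Let P_e be A together with a black queen on (x₀+8e, y₀), with White to move. Then for every e ∈ ℕ:

(a) If White wins G_e, he wins P_e. Otherwise P_e is a draw.

(b) If White wins, the value of P_e is at least that of G_e. If φ_e(∅)=0, the value of P_e is finite.

(c) Every winning strategy for White in either game computes one in the other.

### The idea

White always threatens mate in one, so Black must check forever. A black rook drives the white king through a finite maze, which is the flow chart of a program. At certain squares the rook has no check, and a distant queen must give one through a slit. Four such checks carry that queen once around the maze and change her distance from it by a prescribed amount. Four queens thus serve as counters.

A discovered check lets Black send a second rook arbitrarily far away, where it obstructs one orbit of the queens. This lets her choose an arbitrarily large number without being able to count forever.

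Delaying a mate by checks, and choosing a number by a long move, are ideas from [Wä, EH]. Simulation by chess gadgets goes back to [FL]. The construction below is self-contained, and no attempt is made to economize on pieces.

## 2. The parts

A square (x,y) is *dark* if x+y is even, and *light* otherwise. White pawns move in the direction of increasing y. We start from a large block Ω = [−M,M]² filled with the following **background**:

> a white pawn on every dark square, and a black bishop on every light square.

We then empty some squares and replace a few pieces. Any square of Ω not mentioned keeps its background piece.

The active pieces are:

- the white king, which stays on dark squares;
- a black rook called the *driver*;
- five black *far pieces*, namely queens Q₁,…,Q₄ and a rook R;
- one dark-squared black bishop, the *gun*.

Patterns are given in local coordinates and may be translated by any vector with even coordinate sum. Rotating or reflecting a pattern moves its exceptional squares, but pawns still move upward.

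**Throne.** For one light square c, put the black king on c, empty c+(1,2), and put white knights on c+(0,4) and c+(2,4).

**Corridors.** A *corridor* is a sequence of distinct light squares, its *nodes*, whose steps are alternately of the forms (±2,0) and (0,±2). We empty the nodes and the dark midpoints of the steps.

A corridor is *straight* if all its horizontal steps agree and all its vertical steps agree. Its midpoints then lie on a diagonal. Reversing the sign of one kind of step produces a right-angle *bend*.

**Channels.** A *channel* is a horizontal or vertical segment or half-line of empty squares. It starts at a dark square, its *terminal*. For a horizontal channel we also empty every dark square directly below it. Thus no pawn can interpose against a check along a channel.

**Gadgets.** Each corridor below continues straight in the direction shown. We regard it as part of the gadget up to its first bend. The diagrams use these symbols:

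```
.  background                 o  empty dark square on the king's route
+  empty light square         x  other empty dark square
|  channel                    \  empty diagonal
n  black knight               B  white bishop
```

The **junction** consists of the step between (0,1) and (0,−1), with four straight arms. We may rotate it or omit an arm.

```
              Junction
  3   +  o  +  .  .  .  +  o  +
  2   .  .  o  .  .  .  o  .  .
  1   .  .  +  o  +  o  +  .  .
  0   .  .  .  .  o  .  .  .  .
 -1   .  .  +  o  +  o  +  .  .
 -2   .  .  o  .  .  .  o  .  .
 -3   +  o  +  .  .  .  +  o  +
     -4 -3 -2 -1  0  1  2  3  4
```

The **refuge** has the entrance corridor …, (−3,4), (−3,2), (−1,2), and the further empty squares (−1,1) and (0,0). Three gadgets extend it.

- The **diode** adds the empty squares (0,1) and (0,2), a black knight on (1,4), and the exit corridor (1,2), (1,0), (3,0), (3,−2), ….
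- The **sensor** adds to the refuge a channel running down from the terminal (0,0), the empty square (−1,−1), and a black knight on (−3,−2).
- The **call** adds to the sensor the empty square (0,2), a white bishop on (2,2), and the same exit corridor as the diode.

```
               Diode                              Call
  4   o  +  .  .  .  n  .  .  .       o  +  .  .  .  .  .  .  .
  3   .  o  .  .  .  .  .  .  .       .  o  .  .  .  .  .  .  .
  2   .  +  o  +  x  +  .  .  .       .  +  o  +  x  +  B  .  .
  1   .  .  .  o  +  o  .  .  .       .  .  .  o  .  o  .  .  .
  0   .  .  .  .  o  +  o  +  .       .  .  .  .  o  +  o  +  .
 -1   .  .  .  .  .  .  .  o  .       .  .  .  x  |  .  .  o  .
 -2   .  .  .  .  .  .  .  +  o       .  n  .  .  |  .  .  +  o
 -3   .  .  .  .  .  .  .  .  .       .  .  .  .  |  .  .  .  .
     -4 -3 -2 -1  0  1  2  3  4      -4 -3 -2 -1  0  1  2  3  4
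```

Sensors and calls may be rotated or reflected, so that the channel points in any of the four directions. If the channel is horizontal, we choose the symmetry that puts the square (−1,−1) below it. The diode and the next two gadgets are used only in the orientation shown.

The **switch** consists of:

- the corridor …, (−4,−3), (−2,−3), (−2,−1), (0,−1), (0,1), (−2,1), (−2,3), …, which enters from the southwest and leaves by *exit 1* to the northwest;
- the corridor (−1,0), (1,0), (1,−2), (3,−2), …, which is *exit 2*;
- the further empty squares (−1,−2), (−1,−3), (−2,−4), (0,−4), and a black knight on (−1,−6).

The **launcher** consists of:

- the entrance corridor …, (−3,−4), (−3,−2), (−1,−2);
- the exit corridor (1,0), (1,2), (−1,2), (−1,4), …;
- the further empty squares (−1,−1), (0,0), (0,−2), (1,−2);
- a long empty diagonal (1,−1), (2,−2), …, passing through a square H and ending at the gun on H+(10,−10).

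We also empty both lower diagonal neighbours of H and of the gun, so that no pawn attacks either square.

```
               Switch                           Launcher
  4   o  .  .  .  .  .  .  .  .       .  +  o  +  .  .  .  .  .
  3   +  o  +  .  .  .  .  .  .       .  .  .  o  .  .  .  .  .
  2   .  .  o  .  .  .  .  .  .       .  .  .  +  o  +  .  .  .
  1   .  .  +  o  +  .  .  .  .       .  .  .  .  .  o  .  .  .
  0   .  .  .  +  o  +  .  .  .       .  .  .  .  o  +  .  .  .
 -1   .  .  +  o  +  o  .  .  .       .  .  .  o  .  \  .  .  .
 -2   .  .  o  +  .  +  o  +  .       .  +  o  +  x  +  \  .  .
 -3   +  o  +  x  .  .  .  o  .       .  o  .  .  .  .  .  \  .
 -4   o  .  x  .  x  .  .  +  o       o  +  .  .  .  .  .  .  \
 -5   +  .  .  .  .  .  .  .  .       .  .  .  .  .  .  .  .  .
 -6   .  .  .  n  .  .  .  .  .       .  .  .  .  .  .  .  .  .
     -4 -3 -2 -1  0  1  2  3  4      -4 -3 -2 -1  0  1  2  3  4
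```

The *route squares* are the corridor midpoints and the other squares marked `o`. All black knights stand on light squares, and none attacks a route square.

**Spacing.** In the assembly in Section 4, distinct parts are separated by at least 30 squares of background, except where they are said to meet. Every corridor between two gadgets has a bend. A channel meets other channels, or the boundary of Ω, only at distance more than 30 from its terminal.

## 3. Local play

**Lemma 1.** While the throne is intact, Black is not stalemated, and any black move that is not a check allows mate in one.

*Proof.* The black king is surrounded by four immobile black bishops and four white pawns, each protected by a pawn. Either white knight mates on c+(1,2). By the spacing, the only black moves that affect the throne are captures of a knight by an adjacent bishop. Such a capture is legal, and the other knight then mates. ∎

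We use the following terminology.

- **White can force X** means that he has a strategy by which, within a bounded number of moves, either X happens or he mates Black.
- **Black can force X** means that she has a strategy consisting only of checks by which either X happens, or White is mated, or play continues forever.

For the first kind of claim we must list all of Black's checks. For the second we must list all of White's replies. The next two lemmas reduce both tasks to inspecting the diagrams.

In every line considered below, the following conditions hold whenever Black is to move:

- the white king is on a route square;
- the driver, if still present, is on neither the king's rank nor his file;
- every far piece is on a channel and is more than 20 squares from the king.

No check or reply in these lines touches the throne.

**Lemma 2.** In these lines, the white king can never move to a light square. A check by the driver from an adjacent light square can be answered only by a diagonal king move.

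*Proof.* Look along the four diagonals from a light square next to the king. On each, the first piece is a background bishop, unless it is the driver or the single knight of the gadget. So the square is attacked or protected by a bishop.

The nearby white pawns and bishops capture only on dark squares, and an adjacent check cannot be blocked. ∎

If the driver is on (a,b) and the king on (c,d), call (a,d) and (c,b) the two *corners*.

**Lemma 3.** In these lines, every check by Black is of one of the following kinds.

1. The driver moves to a corner.
2. The king is on the terminal of a channel, and a far piece moves onto that channel.
3. The king is in a gadget whose channel already holds a far piece, and that piece moves to the terminal.
4. The king is in the launcher, and the gun moves or is uncovered.

*Proof.* A background bishop attacks only light squares. So does a black knight after one move. Neither can give a direct check. The driver can give a direct check only from a corner.

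Consider the lines through the king, other than a channel or the gun's diagonal starting at his square. A rank or file meets a white piece or two black pieces within ten squares. A diagonal ends at a white piece, either in the gadget or at the next bend of the route. Since the driver is not on the king's rank or file, only the gun can be uncovered with check. The gun's moves reach no such line outside the launcher.

By the spacing, a far piece can get near the route only along a channel on which it already stands, and then only inside that channel's gadget. The diagram shows that the terminal is the only square of the channel from which a route square other than the terminal is visible. This leaves cases 2 and 3. ∎

For consecutive nodes a,b, let [a,b] denote the situation with the driver on a, the king on the midpoint of ab, and White to move. We write K(x,y) and D(x,y) for moves of the king and the driver.

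**Lemma 4 (corridors and junctions).** From [a,b], White's legal moves are exactly those to the midpoints of steps bc perpendicular to ab. After such a move, Black's only check is the driver's move to b, giving [b,c].

*Proof.* By symmetry take a=(0,−1) and b=(0,1), with the king on (0,0). The driver attacks (±1,−1). Each of (±1,1) is either the midpoint of a step at b or holds a white pawn.

After K(1,1), say, the corners are b and (1,−1). The second gives no check. Indeed (1,0) is not congruent to the nodes modulo 2ℤ², so it holds a bishop. ∎

So the king is driven forward along a corridor. If he enters a junction by a northern arm, he leaves by a southern arm of his choice, and conversely. A three-armed junction is therefore a **fork**, where White chooses, or a **merge**, according to the direction in which it is used.

In a refuge, diode, sensor or call, the same argument brings the driver to (−1,2) and the king to (−1,1). Provided the channel, if any, is unoccupied, White's only move is K(0,0). The corners are then (−1,0), which holds a black bishop, and (0,2). The latter gives check only if (0,1) is empty, that is, only in the diode. In particular, **White wins in a refuge**.

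**Lemma 5 (diode).** If the king enters a diode by its entrance, each player can force him to leave by its exit. If he enters by its exit, Black mates him.

*Proof.* *White's strategy.* After K(0,0) D(0,2)+ he plays K(1,1). The corners are (1,2) and (0,1), and he answers either check with K(2,0).

- From (1,2), the only check is D(1,0)+, since the corner (2,2) is screened by the bishop on (2,1). The king is now in the exit corridor.
- From (0,1), the only check is D(0,0)+. The pawn on (1,−1) captures the driver, and Black has no further check.

*Black's strategy.* She answers a king on (−1,1), (0,0) or (1,1) by putting the driver on (−1,2), (0,2) or (1,2) respectively. No pawn can capture on (0,2) or interpose on (0,1). The king can only step along the route. If he ever reaches (2,0), she plays D(1,0)+.

*Backward entry.* From [(3,0),(1,0)], White must play K(1,1). Then D(1,0) is mate: the driver attacks (0,0) and (2,0), the knight attacks (0,2), and (2,2) holds a white pawn. ∎

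**Lemma 6 (switch).** Black can force the king to leave a switch by the exit of her choice. White can force him to leave by one of the two exits. In both cases the switch is unchanged.

*Proof.* The knight guards (−2,−4). So play reaches the driver on (−2,−3) and the king on (−2,−2), and White must play K(−1,−1). Both corners give check.

*First option: D(−2,−1)+.* The line continues

> K(0,0) D(0,−1)+, K(−1,1) D(0,1)+,

and the king is in exit 1. Both king moves are forced. Black has two other checks along the way. With the king on (0,0) she can capture on (−2,0), and the pawn on (−3,−1) recaptures. With the king on (−1,1) she can play D(−1,−1)+, and the pawn on (0,−2) captures.

*Second option: D(−1,−3)+.* No pawn can capture or interpose. White may return to (−2,−2), when D(−2,−3)+ repeats the position. Otherwise the line continues

> K(0,0) D(−1,0)+, K(1,−1) D(1,0)+,

with the second king move forced, and the king is in exit 2. With the king on (0,0), the other corner (0,−3) holds a black bishop. With the king on (1,−1), the other check is D(−1,−1)+, and the pawn on (0,−2) captures.

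Whenever the driver is captured, Black has no further check. White's strategy is never to return to (−2,−2). ∎

Call a move onto a channel *safe* if it gives check along the channel and the checking piece cannot be captured.

**Lemma 7 (sensor).** Suppose the king steps onto the terminal of a sensor. If no far piece can move onto its channel, White wins. A safe move onto the channel is mate.

*Proof.* The driver has no check, which gives the first claim. For the second, the driver attacks (−1,1), the knight attacks (−1,−1), and (1,±1) hold white pawns. ∎

**Lemma 8 (call).** Suppose the king enters a call whose channel holds no far piece.

(a) If a far piece has a safe move onto the channel, Black can force the king to the exit with that as the only move by a far piece.

(b) White can force the king to the exit in such a way that one of the following holds:

- some far piece has been captured; or
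- apart from moves of the king and driver along their routes, exactly one move has been made, namely a check by a far piece along the channel.

*Proof.* (a) After K(0,0) and the safe check, White's only move is K(1,1). After D(1,2)+ his only move is K(2,0), because the far piece attacks (0,0). Then D(1,0)+ puts him in the exit corridor.

(b) After K(0,0), Black must check along the channel with some far piece X. By the spacing, X lands far from the terminal. White plays K(1,1).

The corner (−1,1) is screened by the bishop on (0,1). So Black's checks are D(1,2)+ and, if X is a queen, the move of X to (0,0). In the latter case the king captures X. We are then back at the start of this analysis with one queen fewer, which can happen at most four times.

After D(1,2)+, White plays K(2,0). The corner (2,2) is screened by the bishop on (2,1). So Black's checks are D(1,0)+ and the move of X to (0,0). In the latter case the white bishop on (2,2) captures X, and D(1,0)+ is the only check left.

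After D(1,0)+ the king goes on to (3,−1). No later route square is visible from the terminal. ∎

**Lemma 9 (launcher).** Suppose the king enters the launcher while R is on H. Black can force him to the exit while making any one move of R that she chooses. White can force him to the exit in such a way that, apart from moves of the king and driver along their routes, exactly one move has been made, and that by R.

*Proof.* Play reaches the driver on (−1,−2) and the king on (−1,−1). White must play K(0,0), which is legal because R screens the gun.

The corner (−1,0) holds a black bishop, and the corner (0,−2) is screened by the bishop on (0,−1). So Black's checks are exactly the moves of R, each of which uncovers the gun. White cannot capture the gun, and no pawn can step onto a dark diagonal. The line continues

> K(1,1) D(1,−2)+, K(0,2) D(1,2)+,

and the king is in the exit corridor. Both king moves are forced. For the second, note that the gun attacks (0,0) and that no pawn can capture or interpose. In each case the driver's other corner gives no check.

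Black's remaining checks are by the gun. It can move to (0,0) when the king is on (1,1), or capture on (−1,1) when the king is on (0,2). In either case the king captures it.

With the king then on (0,0), the driver has no check, as before. With the king on (−1,1), the corners (1,1) and (−1,−2) are screened by the bishops on (0,1) and (−1,0). So White wins in both cases. ∎

### Wires

Let Λ be the lattice generated by (2,2) and (2,−2). In a directed corridor, the nodes from which a vertical step starts are all congruent modulo Λ. Call this coset the *class* of the corridor. There are four classes.

Two straight corridors of the same direction and class differ by a translation in Λ. Changing the lengths of two perpendicular stretches of a corridor translates the rest of it by any desired element of Λ. Hence, given room, an exit can be joined by a corridor to any entrance of the same class.

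A diode changes the class by (2,0). A **shifter** is a switch whose exit 1 leads to a refuge. It changes the class by (1,1), and by Lemma 6 each player can force the king through it.

These two vectors generate all differences of classes. So any exit can be joined to any entrance by a **wire**: a chain of corridors passing through at most one shifter and then through one or two diodes.

Where two connections must cross, we insert a four-armed junction, rotated if necessary. One connection runs from northwest to southeast, and the other from southwest to northeast. Each of the four resulting pieces is made into a wire.

By Lemma 4, the king can go straight through such a crossing. His only alternative is to turn backward into the other incoming wire. There he enters a diode by its exit and is mated.

Thus **each player can force the king to follow any connection from its start to its end**, whatever crossings it has.

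## 4. Programs and their positions

A *program* is a finite flow chart acting on counters c₁,…,c₄ ≥ −1 and a *timer* t ≥ 1. Its instructions are as follows.

- **LAP(j,δ,ε)**, where 1≤j≤4, δ∈{−1,0,1} and ε∈{0,1,2,3}. It fails if c_j<0 or if t = 8c_j+2ε+j. Otherwise it adds δ to c_j.
- **ZERO(j)**. This is LAP(j,0,0), except that it also fails if c_j>0.
- **RESET**. Black chooses a new value t≥1.
- **BLACK** and **WHITE**. The named player chooses one of two next instructions.
- **STOP**. It always fails.

A *configuration* consists of an instruction and values of the counters and timer. If its instruction fails, it has no successor. We assume that the program has exactly one RESET and at least one LAP for each counter.

### Rays

Use coordinates (ρ,o), called *distance* and *offset*, on the four sides of Ω:

| side | east | north | west | south |
|---|---|---|---|---|
| square | (ρ,o) | (−o,ρ) | (−ρ,−o) | (o,−ρ) |

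A *ray* is a half-infinite channel of constant offset, running outward from the terminal of its own call gadget.

Number the LAP and ZERO instructions i=1,…,ℓ in nondecreasing order of j. Let Δ be a large multiple of 4, and put K=(ℓ+1)Δ and L=(ℓ+10)Δ. Instruction i, with parameters j,δ,ε, gets one ray on each side:

| ray | side | offset |
|---|---|---|
| N_i | north | iΔ |
| W_i | west | K − iΔ + ε |
| S_i | south | −K + iΔ − ε + 4δ |
| E_i | east | −iΔ |

There are two further southern rays: V, with offset −K−Δ, and V′, with offset v = −K−2Δ. Every ray has its terminal at distance L or L+1, whichever is dark. The rays are pairwise disjoint.

Let H be a square of V that is dark and at distance about 2L. A horizontal channel C runs from H to the terminal of a call about Δ/4 to the east. The launcher lies about Δ/4 to the northwest of H, and its diagonal passes through H.

### Bundles and audits

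For each j, the eastern rays of the instructions for counter j are consecutive. They form one *bundle* B_j. Every other ray is a bundle by itself.

Each bundle gets a sensor. Its channel is perpendicular to the rays, at distance about 3L, and crosses exactly the rays of that bundle. It starts about Δ/4 before the first of them and ends ten squares beyond the last.

A far piece on a ray of the bundle can move along that ray to the crossing. No pawn attacks the crossing, because the dark squares below the horizontal channel are empty. A far piece on any other ray, or on C but not on V, cannot reach the sensor's channel in one move.

An **audit** of five distinct bundles is a series of five forks. The side exit of each fork is wired to the sensor of one of the bundles. Lemmas 4 and 7 give:

> **(A)** If one of the five bundles is unoccupied, White can force mate. If all five are occupied, Black can force the king to the end of the audit, and so can White.

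### Modules

Each instruction becomes a module.

- LAP or ZERO number i consists of the calls of N_i, W_i, S_i, E_i, in this order. Its *intended piece* is Q_j.
- RESET consists of the call of V, the call of C, the launcher, and the call of V′. Its intended piece is R.
- BLACK is a switch, WHITE is a fork, and STOP is a refuge.

The *home* of Q_j is B_j, and the home of R is V′. After every call, and after the launcher, we insert an audit. It lists the homes of the four other far pieces and the bundle on which the intended piece should now stand. After the call of a ray, this is the bundle of that ray. After the call of C and after the launcher, it is V.

We wire the modules together according to the flow chart, using merges wherever several wires have the same destination.

### Layout

First draw the channels in the real plane at scale Δ=1, treating gadgets as points and ignoring bounded terms. All entrances and exits are accessible from the central component of the complement of the channels and the gun's diagonal. Indeed, the gadgets attached to these lines sit at free ends, and no strip between different bundles is closed off.

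Draw the connections in that component as polygonal arcs with slopes ±1, in general position. Include the detours needed for bends, shifters and diodes, and put junctions at the crossings. For Δ large enough, the arcs can be replaced by wires that satisfy the spacing conditions, since all the necessary adjustments are bounded independently of Δ.

Choose a multiple M of 4 so large that everything except the rays lies in [−M/10,M/10]². Put the throne near (M/2,M/2). Set U=2M+2K.

Finally, we add some white pawns outside Ω.

- For each ZERO instruction i, a **plug** stands on N_i at distance 2M+5+iΔ.
- A **spur** occupies the southern squares with offset v+2 and M < ρ ≤ U+v. It lies between V′ and V.

A piece that has checked along a plugged ray has no plug between itself and the terminal, so plugs do not affect (A).

A position **represents** a configuration if:

- the driver and king are in a fixed situation [a,b] at the entrance of the instruction's module;
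- each Q_j is on a ray of B_j, with ρ+o = 2M+j+8c_j;
- R is on V′, with ρ−v = U+t;
- everything else is as constructed.

Such a position is finite.

## 5. The simulation

**Lemma 10.** In a position representing a configuration at LAP or ZERO number i, the queen Q_j can give four successive checks along N_i, W_i, S_i, E_i if and only if the instruction does not fail. In that case the four moves are unique and safe, and afterwards Q_j represents c_j+δ.

*Proof.* Suppose a queen is on a ray outside Ω, and put u=ρ+o. Only one of her lines meets a given ray on the next side counterclockwise. For the moves east to north, north to west, west to south and south to east, that line is respectively

x+y=u,  y−x=u,  −x−y=u,  x−y=u.

If the new ray has offset o′, she arrives with ρ′−o′=u. So her new value of ρ+o is u+2o′.

Put u₀=2M+j+8c_j. The four moves therefore use the parameters

u₀,  u₁=u₀+2iΔ,  u₂=u₀+2K+2ε,  u₃=u₀+2iΔ+8δ,

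and she ends with ρ+o=u₀+8δ, as required. It remains to determine when a move is obstructed.

*The block.* A line with parameter u misses Ω exactly when u>2M. If c_j=−1, the first move runs into the solid corner of Ω. If c_j≥0, all four lines miss Ω.

*Other queens and plugs.* These lie on the eastern and northern sides, so only the moves with parameters u₀, u₁, u₃ could meet them. These parameters are congruent to j modulo 8. Eastern and northern offsets are multiples of 4. So Q_k has ρ±o ≡ k (mod 8), and a plug has ρ±o ≡ 5 (mod 8). Neither lies on the path.

*Landing behind a plug.* The queen lands on N_i at distance 2M+j+8c_j+iΔ. For c_j≥0 this is in front of the plug, and so gives check, exactly when c_j=0.

*The spur and R.* Only the third move crosses their files. It does so at the southern squares with

ρ−o = u₂ = U+8c_j+2ε+j.

The spur has ρ−o<U, so it is missed. The rook has ρ−o=U+t, so it blocks the move exactly when t=8c_j+2ε+j.

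No white piece attacks any of the four landing squares, so the checks are safe. ∎

**Proposition 11.** Let a position represent a configuration γ.

**(W)** White can force a position representing a successor of γ. At a WHITE instruction he can choose the successor. In particular, if γ has no successor, he mates. The number of moves needed is bounded in terms of the program alone.

**(B)** If γ has a successor, Black can force a position representing one. Except at a WHITE instruction, she can choose the successor.

These strategies are computable from the choices made.

*Proof.* For BLACK, WHITE and STOP, this is Section 3.

*White's strategy in the other modules.* He follows Lemmas 8 and 9. At each audit he goes to the sensor of an unoccupied bundle if there is one, and wins by (A).

Consider a call reached with the far pieces on their intended bundles and its channel unoccupied. If a far piece is captured during the call, the remaining pieces cannot occupy five disjoint bundles. If a piece other than the intended one gives the check, its home becomes empty. In both cases White wins at the next audit.

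So Black survives that audit only if the intended piece made exactly one move, a check along the called channel. The channel of the next call is then unoccupied, and the argument repeats.

*LAP and ZERO.* The preceding argument and Lemma 10 give (W). Lemmas 8(a) and 10, with (A), give (B).

*RESET.* Since t≥1, the rook is beyond the end of the spur. Its unique move onto V is horizontal. Its unique move from there onto C is up V to H. Both moves are safe.

In the launcher, R makes one arbitrary move, and the next audit requires it to be on V. It must then move horizontally to V′. This is blocked by Ω or by the spur unless ρ>U+v. For every ρ>U+v it is possible and safe. So the possible new values of t=ρ−v−U are exactly the positive integers. This proves (W) and (B) for RESET. ∎

## 6. Proofs of the theorems

### Ordinary computation

An increment of c_j is LAP(j,1,0). The instruction "if c_j=0 go to p, otherwise decrement c_j and go to q" is a BLACK choice between

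- ZERO(j), then go to p;
- LAP(j,−1,0), then LAP(j,0,0), then go to q.

The incorrect branch always fails. All these instructions have ε=0, so **the timer never makes them fail when t≡5 (mod 8)**. Thus Black can never falsify an ordinary counter computation, and for such t she can always carry it out.

By Minsky's theorem [Mi, Chapters 11 and 14], for every partial computable F there is a two-counter program that turns (2^x3^n, 0) into (2^{F(x,n)}, 0). It runs forever if F(x,n) is undefined.

With x in c₃ and n in c₁, we can form 2^x3^n in c₂, using c₄ as scratch space. We can then run Minsky's program on c₂,c₄ and put the binary logarithm of the result in c₃. So we have a subroutine that replaces c₃ by F(c₃,c₁) and leaves the other counters zero.

### The universal program

Code pairs (e,s) by positive integers ⟨e,s⟩. Start with c₃=e, the other counters zero, and t=5.

0. Replace c₃ by ⟨e,∅⟩.
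1. With c₃=⟨e,s⟩, compute φ_e(s). If the result is 0, STOP. Otherwise continue with c₃ unchanged.
2. RESET. Then, as long as Black chooses, repeat the following: execute the eight instructions LAP(j,0,ε) with j∈{1,2} and ε∈{0,1,2,3}, and then increment c₁ and c₂.
3. Clear c₂, append c₁ to the sequence coded in c₃, and clear c₁.
4. As long as White chooses, increment c₁.
5. Append c₁ to the sequence coded in c₃, clear c₁, and go to step 1.

In step 2, the iteration with c₁=c₂=n fails exactly when t∈{8n+1,…,8n+8}. So **Black cannot stay in step 2 forever**, whichever t she chooses. On the other hand, she can produce any number b by choosing t=8b+5 and leaving after b iterations. This choice keeps t≡5 (mod 8).

Apply Section 4 to this program, and fix an initial ray for each queen. Let P_e represent the initial configuration. Only the position of Q₃ depends on e, and it has the form (x₀+8e,y₀).

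### Proof of Theorem 2

By following (W), White is never mated. So Black never wins P_e.

Suppose τ is a winning strategy for White in G_e. He follows (W), and in step 4 he produces the number prescribed by τ. Unless he mates earlier, each execution of step 2 ends and supplies a move for Black, and all computations are correct. The program therefore follows a play of G_e according to τ, and reaches STOP. So White wins P_e, by a strategy computable from τ.

If φ_e(∅)=0, a bounded number of instructions is executed before a failure, whatever Black does. Each takes boundedly many moves, so P_e has finite value.

For the converse we prove the following by induction on α.

> If a position represents the start of step 1, with c₃=⟨e,s⟩, the other counters zero and t≡5 (mod 8), and it has value α, then |s| is defined and |s|≤α.

Let White play a value-reducing strategy, and let Black follow (B). Since White's strategy wins, the play cannot be infinite and he cannot be mated. Since every black move in (B) is a check that he cannot answer with mate, the simulation continues as long as Black has a successor to choose.

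It follows that φ_e(s) converges. If it returns 0, then |s|=0. Otherwise let Black produce any number b in step 2. White must eventually leave step 4, with some number w. Play then reaches the start of step 1 for sbw, in a position of value less than α. By induction |sbw|<α. Since b was arbitrary, |s|≤α.

Black can also force play through step 0, so this proves (a) and (b).

Finally, take any winning strategy for White in P_e and run it against Black's computable strategy above. Reading off White's numbers in step 4 gives a strategy in G_e. It is winning, since otherwise there would be an infinite chess play consistent with the given strategy. This proves (c). ∎

### Proof of Theorem 1

We use the following classical results of Kleene and Spector; see [Sa].

- For every Π¹₁ set X⊆ℕ there is a uniformly computable sequence of trees T_n⊆ℕ^{<ω} such that n∈X if and only if T_n is well-founded.
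- The ranks of computable well-founded trees are unbounded in ω₁^CK.
- The least fixed point of a positive arithmetical operator on subsets of ℕ is Π¹₁, and each of its elements enters at a stage below ω₁^CK.

*Upper bounds.* Finite positions are coded by natural numbers. The recursive definition of "White wins" is a positive arithmetical induction, and a position entering at stage α has value at most α. So the set of won positions is Π¹₁, and every value is a computable ordinal.

*(a)* Given a computable tree T, we can effectively find e such that φ_e is total and returns 0 exactly when the sequence of Black's numbers is not in T. White wins G_e, and hence P_e, if and only if T is well-founded. This gives Π¹₁-hardness.

*(b)* If T is well-founded, the value of that G_e is at least the rank of T. By Theorem 2(b), the values of the positions P_e are unbounded in ω₁^CK.

It remains to see that no ordinal β<ω₁^CK is skipped. Among positions reachable from the P_e, let α be the least value that is at least β, and suppose α>β. If Black is to move in a position of value α, some move leads to a value greater than β, which by minimality is α. So we may assume that White is to move. Then α=α′+1, where α′≥β is also attained. This contradicts minimality.

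*(c)* The set is Σ⁰₁ because mate in n is uniformly decidable [BHS]. Given a Turing machine, choose e such that φ_e(∅)=0 if the machine halts and φ_e(∅) diverges otherwise. Then P_e has finite value in the first case and is drawn in the second.

Every position used above has at most N=|A|+1 pieces. ∎

### Further consequences

Parts (a) and (b) below were known for positions with infinitely many pieces [BT]. The underlying abstract games go back to Blass [Bl].

**Corollary 12.**

(a) For every hyperarithmetic set X, there is a finite position won for White in which every winning strategy computes X.

(b) There is a drawn finite position in which one computable strategy for White defeats every hyperarithmetic strategy for Black.

(c) If ZFC is consistent, there is a drawn finite position that ZFC does not prove to be drawn.

*Proof.* (a) Both X and its complement are Π¹₁. Consider the game in which Black names n, White declares whether n∈X, and Black must then descend the tree that is well-founded exactly when the declaration is true. White wins, and every winning strategy declares correctly. Apply Theorem 2(c).

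(b) Use the game in the proof of Theorem 1(a) for Kleene's computable tree that has an infinite path but no hyperarithmetic one [Sa]. The position is drawn. Let White follow (W), always choosing 0 in step 4. Any black strategy that survives against this computes an infinite path.

(c) Let φ_e(∅) search for a contradiction in ZFC and return 0 if it finds one. By Theorem 2, ZFC proves that P_e is drawn if and only if ZFC is consistent. Apply Gödel's second incompleteness theorem. ∎
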